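\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=3cm,bottom=3.5cm,right=2.5cm,left=2.5cm]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newtheorem{prop}{Proposition}[section]
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}

\title[Approximate rigidity without entropy]{Many prime multipliers, empirical measures and approximate rigidity without entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A set $P$ of $r\geq2$ primes acts on $\T=\R/\Z$ by multiplication. Furstenberg's conjecture predicts that the Lebesgue measure is the only non-atomic invariant measure, and it is open for every finite $P$. We prove it up to an error which is almost exponentially small in $r$, with no entropy assumption. Let $P$ be the set of the first $r$ primes, or any set of $r$ primes which contains five fixed primes and lies below a fixed power of $r$. For large $r$, the discrepancy and all the nontrivial Fourier coefficients of every non-atomic invariant measure are at most $\exp(-r^{1-\eps})$. The same bound holds for normalized Gauss sums over subgroups containing $P$, to all large moduli. It also holds in the limit for the empirical measures of every irrational point of bounded irrationality exponent, and there the power $r^{1-\eps}$ is optimal apart from $\eps$. Finally, we find the order of the Hausdorff dimension of the set of points whose empirical measures deviate from the Lebesgue measure by a given amount.
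\end{abstract}

\maketitle

\section{Introduction and main theorems}

Throughout, $\T=\R/\Z$, $\|x\|$ is the distance from $x$ to the nearest integer and $e(x)=e^{2\pi ix}$. For an integer $a$, the map $x\mapsto ax$ of $\T$ is denoted by $T_a$. Given a set $P=\{p_1,\dots,p_r\}$ of $r$ primes, $M_P(\T)$ is the set of Borel probability measures on $\T$ which are invariant under $T_p$ for every $p\in P$. We compare a probability measure $\mu$ with the Lebesgue measure through its Fourier coefficients and its {\bf discrepancy},
$$\widehat\mu(k)=\int_\T e(kx)\,d\mu(x),\qquad D(\mu)=\sup_{I}\bigl|\mu(I)-|I|\bigr|,$$
where $I$ runs over all arcs and $|I|$ is the length of $I$.

The following problem grew out of the work of H. Furstenberg \cite{Fur67}.

\begin{conj}\label{conj}
If $r\geq2$, then the Lebesgue measure is the only non-atomic element of $M_P(\T)$.
\end{conj}

The statement becomes weaker as $P$ grows, but it is not known for any finite $P$. The basic result is due to D.J. Rudolph. A.S.A. Johnson \cite{Joh92} extended it to multiplicatively independent multipliers.

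\begin{thm}[\cite{Rud90}]\label{rudolph}
Let $r\geq2$. An ergodic element of $M_P(\T)$ for which some $T_p$, $p\in P$, has positive entropy is the Lebesgue measure.
\end{thm}

The effective forms of Theorem \ref{rudolph} in \cite{BLMV09} and \cite{BJ26} still need a lower bound for the entropy, now at a finite scale. M. Einsiedler and A. Fish \cite{EF10} removed the entropy assumption for semigroups with at least $X^\alpha$ elements up to $X$, and such semigroups are never finitely generated. For finitely many multipliers, the closest result to ours is a recent theorem of S. Kadyrov \cite{Kad26}. For five or more independent multipliers, he proved that the non-atomic invariant measures form a closed set, and that they satisfy $\sup_{k\neq0}|\widehat\mu(k)|\leq1-c$ for some $c>0$ depending on the multipliers. Thus they keep away from the point mass at $0$. We show that, when there are many multipliers, they are extremely close to the Lebesgue measure.

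Fix once and for all a set $P_0$ of five primes and a number $A\geq2$. We call a set $P$ of $r$ primes {\bf admissible} if
$$P_0\subset P\subset[2,r^A].$$
For example, the set of the first $r$ primes is admissible for all large $r$. The letters $c$ and $C$ denote positive constants which depend only on $P_0$ and $A$ and may change from line to line. In all the statements below, $P$ is admissible and $0<\eps<1$. ``Sufficiently large $r$'' means larger than a number which depends only on $P_0$, $A$ and $\eps$.

Our first main result is the following.

\begin{thm}\label{main}
Let $r$ be sufficiently large and $\mu\in M_P(\T)$.
\begin{enumerate}
\renewcommand{\labelenumi}{\rm{(\roman{enumi})}}
\item If $\mu$ has no atom of mass larger than $e^{-r}$, then $|\widehat\mu(1)|\leq\exp(-r^{1-\eps})$.
\item If $\mu$ is non-atomic, then
$$\sup_{k\neq0}|\widehat\mu(k)|\leq\exp(-r^{1-\eps})\qquad\text{and}\qquad D(\mu)\leq\exp(-r^{1-\eps}).$$
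\end{enumerate}
\end{thm}

Neither entropy nor ergodicity is assumed. Theorem \ref{main} does not prove Conjecture \ref{conj} for any $P$, and it says nothing about two multipliers. It confines all possible counterexamples for a large admissible $P$ to an almost exponentially small neighbourhood of the Lebesgue measure.

For the first $r$ primes, a bound $o(1)$ without a rate can be deduced from Kadyrov's theorem by compactness and Wiener's lemma, because a limit as $r\to\infty$ is invariant under every prime. For general admissible sets even this argument is unavailable, since such a limit is only known to be invariant under $P_0$.

Part (i) applies to periodic orbits and gives an estimate for Gauss sums.

\begin{cor}\label{gauss}
Let $r$ be sufficiently large, let $q>r^{2Ar}$ be an integer with no prime factor in $P$, and let $H$ be a subgroup of $(\Z/q\Z)^\times$ which contains $P$. Then
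$$\max_{\gcd(a,q)=1}\Bigl|\frac1{|H|}\sum_{h\in H}e\Bigl(\frac{ah}q\Bigr)\Bigr|\leq\exp(-r^{1-\eps}).$$
\end{cor}

The sum-product estimates in \cite{BGK06} and \cite{Bou08} concern subgroups with $|H|\geq q^\delta$. In Corollary \ref{gauss} the modulus may tend to infinity while $P$ is fixed, and then counting products of elements of $P$ only gives $|H|\gg_P(\log q)^r$.

We turn to individual orbits. For $m\in\Z_{\geq0}^r$ put $u(m)=p_1^{m_1}\cdots p_r^{m_r}$, and let $\Lambda_N=\{0,\dots,N-1\}^r$. The {\bf empirical measures} of $x\in\T$ and their {\bf deviation} are
$$\delta^N_{P,x}=\frac1{N^r}\sum_{m\in\Lambda_N}\delta_{u(m)x},\qquad\Delta_P(x)=\limsup_{N\to\infty}D(\delta^N_{P,x}).$$
For two multipliers these measures were studied by S. Usuki \cite{Usu22}. He showed that the irregular set, on which they do not converge, has Hausdorff dimension $1$. He also showed that, outside a set of Hausdorff dimension zero, all their accumulation points dominate a positive multiple of the Lebesgue measure. The latter result rests on entropy, so it gives no information about a prescribed point such as $\sqrt2$ or $\pi$.

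Our second main result applies to such points. For an irrational $x$, the {\bf irrationality exponent} $\tau(x)$ is the supremum of the $\tau$ for which $|x-a/q|<q^{-\tau}$ has infinitely many rational solutions.

\begin{thm}\label{orbits}
Let $r$ be sufficiently large. Every irrational $x$ with $\tau(x)<\infty$ satisfies
$$\Delta_P(x)\leq\exp(-r^{1-\eps})+Cr^2\exp\bigl(-cr/\tau(x)\bigr).$$
Conversely, for each integer $\tau\geq3$ there is an $x$ with $\tau(x)=\tau$ and $\Delta_P(x)\geq\exp(-2r/\tau)$.
\end{thm}

In particular, $\Delta_P(x)\to0$ as $r\to\infty$ for every irrational $x$ which is not a Liouville number. The theorem says that a large deviation is always caused by good rational approximations. This determines the size of the set on which it occurs.

\begin{thm}\label{dimension}
Let $r$ be sufficiently large and $\log r\leq t\leq r^{1-\eps}$. Then
$$\frac t{2r}\leq\dim_H\bigl\{x\in\T\ \big|\ \Delta_P(x)\geq e^{-t}\bigr\}\leq\frac{Ct}r.$$
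\end{thm}

In our proofs the entropy assumption is replaced by the following estimate.

\begin{thm}\label{nonconc}
Every $\nu\in M_P(\T)$ satisfies
$$\nu\bigl\{y\in\T\ \big|\ 0<\|y\|<r^{-r/8}\bigr\}\leq Ce^{-cr}.$$
\end{thm}

Kadyrov \cite[Theorem 1.1]{Kad26} proved that the mass of a punctured neighbourhood of $0$ tends to zero with the radius, uniformly in $\nu$ but with no rate. We need an explicit radius and an exponentially small mass. As in \cite{Kad26}, the exponents $m$ for which $u(m)y$ is near $0$ form disjoint simplices. Simplices of comparable size can fill only an exponentially small part of a space of dimension $r$, a phenomenon which goes back to C.A. Rogers and G.C. Shephard \cite{RS57}. We prove a discrete form of this, and use Kadyrov's Diophantine estimate to bound the number of sizes that matter.

To deduce Theorem \ref{main}, we condition on the approximate value of $Qx$, where $Q$ is the product of half of the primes in $P$. The use of such fibres comes from B. Host's proof \cite{Hos95} of Theorem \ref{rudolph}. Theorem \ref{nonconc} shows that two points of a fibre usually differ, up to a tiny error, by a fraction whose denominator has many prime factors. We then reduce this denominator to a random divisor, for which the hypotheses of a multilinear estimate of J. Bourgain \cite{Bou08} can be verified. The two results quoted from \cite{Kad26} and \cite{Bou08} are stated as Propositions \ref{kadyrov} and \ref{bourgain}.

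Theorem \ref{nonconc} is proved in Section \ref{sec:nonconc}, Theorem \ref{main} and Corollary \ref{gauss} in Section \ref{sec:main}, and Theorems \ref{orbits} and \ref{dimension} in Section \ref{sec:orbits}.

\section{Proof of Theorem \ref{nonconc}}\label{sec:nonconc}

We use the following result, which is proved by the methods of the Subspace Theorem. It is applied only to the fixed set $P_0$, so its constants do not depend on $r$.

\begin{prop}[{\cite[Proposition 2.1]{Kad26}}]\label{kadyrov}
For integers $h,B\geq2$, let $M_h(B)$ be the maximum over $y\in\R$ of the number of rationals $\xi$ whose reduced denominator has the form $q=\prod_{p\in P_0}p^{z_p}$ and which satisfy
$$p^{z_p}\leq2^{B2^h}\quad(p\in P_0),\qquad 2^h\leq-\log_2\bigl(q|y-\xi|\bigr)<2^{h+1}.$$
There is a constant $C_0$, depending only on $P_0$, such that for all sufficiently large $B$,
$$\#\{h\geq2\mid M_h(B)>C_0B\}\leq C_0B^3\log B.$$
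\end{prop}

Put $E_k=\{h\geq2\mid M_h(2^k)>C_02^k\}$. Then there is a constant $k_0\geq1$ such that
\begin{equation}\label{Ek}
\#E_k\leq Ck8^k\qquad(k\geq k_0).
\end{equation}

Let $P$ be admissible and numbered so that $P_0=\{p_1,\dots,p_5\}$. By increasing $C$, we may assume in this section that $r$ is larger than a suitable constant. We write
$$\lambda_i=\log p_i,\qquad\lambda(m)=\sum_{i=1}^r\lambda_im_i\quad(m\in\Z^r),\qquad L=\frac r8\log r.$$
We have $\lambda_i\leq A\log r$. Since the primes are distinct, we also have
\begin{equation}\label{half}
\sum_{i\in I}\lambda_i\geq\log\bigl(\lceil r/2\rceil!\bigr)\geq2L\qquad\text{whenever }\#I\geq r/2.
\end{equation}

Fix $y\in\R$ and an integer $N\geq100$. We call $m\in\Lambda_N$ {\bf close} if $0<\|u(m)y\|<e^{-L}$. For a close $m$, let $\xi=\xi(m)$ be the integer nearest to $u(m)y$, divided by $u(m)$. The reduced denominator of $\xi$ is $u(z)$ for some $z=z(m)$ with $0\leq z_i\leq m_i$. We put
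$$a=a(m)=m-z,\qquad S=S(m)=-\log\|u(m)y\|>L.$$
Thus $|y-\xi|=e^{-S-\lambda(m)}$. For $0<\theta\leq1/10$, a close point is {\bf $\boldsymbol\theta$-deep} if $\sum_iz_i\geq\theta rN$.

A point of $\Lambda_N$ is {\bf balanced} if at most $r/10$ of its coordinates are smaller than $N/20$. A uniformly chosen coordinate is smaller than $N/20$ with probability at most $0.06$. Hence, by Hoeffding's inequality,
\begin{equation}\label{unbalanced}
\#\{m\in\Lambda_N\mid m\text{ is not balanced}\}\leq e^{-r/400}N^r.
\end{equation}

The following count is used both here and in Section \ref{sec:orbits}.

\begin{prop}\label{count}
For all $y\in\R$, $N\geq100$ and $0<\theta\leq1/10$, the number of points of $\Lambda_N$ which are close, balanced and $\theta$-deep is at most $Cr^2e^{-c\theta r}N^r$.
\end{prop}

We first deduce the theorem from it.

\begin{proof}[Proof of Theorem \ref{nonconc}]
By invariance, $\nu\{0<\|y\|<e^{-L}\}$ is the $\nu$-integral of the proportion of close points in $\Lambda_N$. Put $K=\lceil N/40\rceil$. If $m$ is close and balanced and all $a_i<K$, then at least $9r/10$ indices satisfy $z_i\geq N/40$, so $m$ is $1/50$-deep. If $m$ is close and $a_i\geq K$ for some $i$, then the point $m'\in\Lambda_N$ obtained by lowering $m_i$ by $K$ satisfies $0<\|u(m')y\|<2^{-K}$. Using invariance again, together with (\ref{unbalanced}) and Proposition \ref{count}, we get
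$$\nu\{0<\|y\|<e^{-L}\}\leq e^{-r/400}+Cr^2e^{-cr}+r\,\nu\{0<\|y\|<2^{-K}\}.$$
The last term tends to $0$ as $N\to\infty$. Since $e^{-L}=r^{-r/8}$, the theorem follows.
\end{proof}

For the proof of Proposition \ref{count}, we put
$$n=\Bigl\lfloor\frac{\theta r}{1000A}\Bigr\rfloor.$$
We may assume that $n\geq k_0$, because otherwise $\theta r$ is bounded and the proposition is trivial.

We attach two sizes to a close point $m$. Let $b$ be the $\lceil r/5\rceil$-th smallest of $a_1,\dots,a_r$. The {\bf class} of $m$ is the integer $j\geq0$ with $2^j\leq b+1<2^{j+1}$. Then $2^j\leq N$ and
\begin{equation}\label{class}
\#\{i\mid a_i<2^{j+1}\}\geq r/5,\qquad\#\{i\mid a_i\geq2^j-1\}\geq4r/5.
\end{equation}
The {\bf level} of $m$ is the integer $h\geq2$ with
$$2^h\leq\frac{G(m)}{\log2}<2^{h+1},\qquad\text{where}\quad G(m)=S+\sum_{i=1}^5\lambda_ia_i.$$
A level $h$ is {\bf exceptional} if $h\in E_n$ or $2^{h+n}>N$. We show that each class is small, that the other levels are small in total, and that the exceptional levels essentially meet only a few classes.

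\begin{lem}\label{packing}
For each $j\geq0$, the set $X_j$ of close, balanced and $\theta$-deep points of class $j$ has at most $e^{-3n}N^r$ elements.
\end{lem}

\begin{proof}
For $m\in X_j$, define weights $w_i\in[0,1]$ by
$$w_i=\begin{cases}\min\{1,z_i/2^j\},&a_i<80\cdot2^j,\\0,&\text{otherwise.}\end{cases}$$
We claim that $\sum_iw_i\geq\theta r$. Suppose first that $2^j\leq N/80$. By (\ref{class}) and since $m$ is balanced, at least $r/10$ indices satisfy both $a_i<2^{j+1}\leq N/40$ and $m_i\geq N/20$. For these we have $z_i\geq N/40\geq2^j$, and so $w_i=1$. Suppose next that $2^j>N/80$. Then all $a_i<N<80\cdot2^j$. Since $2^j\leq N$, we get $w_i\geq z_i/N$ for all $i$, and the claim holds because $m$ is $\theta$-deep.

A {\it shadow} of $m$ is a point $\tilde m\in\Lambda_N$ obtained as follows. Choose a set $I$ of $n$ indices with $w_i>0$ and, for each $i\in I$, replace $m_i$ by one of the $2^jw_i$ non-negative integers in $[z_i-2^j,z_i-1]$. Notice that $I=\{i\mid\tilde m_i<z_i\}$, so different choices give different shadows. We have $\theta r\geq2000n$ and $w_i\leq1$. Hence the number of shadows of $m$ is
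\begin{equation}\label{shadows}
2^{jn}\sum_{\#I=n}\prod_{i\in I}w_i\geq2^{jn}\,\frac{(\theta r-n)^n}{n!}\geq(1999\cdot2^j)^n.
\end{equation}
Each shadow satisfies $\tilde m\leq m$ coordinatewise and
\begin{equation}\label{shift}
\lambda(m-\tilde m)\leq81\cdot2^j\,nA\log r\leq2^jL/4.
\end{equation}

Suppose that $m,m'\in X_j$ have a common shadow $\tilde m$, and let $\xi',z',a'$ be the data of $m'$. We show that $\xi=\xi'$. Write $\vee$ and $\wedge$ for the coordinatewise maximum and minimum. If $\xi\neq\xi'$, then
$$e^{-\lambda(z\vee z')}\leq|\xi-\xi'|\leq|y-\xi|+|y-\xi'|<2e^{-L-\lambda(\tilde m)},$$
that is,
\begin{equation}\label{separation}
\lambda(z\vee z')>\lambda(\tilde m)+L-\log2.
\end{equation}
On the other hand, we have coordinatewise
$$z\vee z'\leq\tilde m+(m-\tilde m)+(m'-\tilde m)-a\wedge a'.$$
By (\ref{class}), at least $3r/5$ coordinates of $a\wedge a'$ are at least $2^j-1$. So (\ref{half}) gives $\lambda(a\wedge a')\geq(2^j-1)L$. Together with (\ref{shift}), this yields
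$$\lambda(z\vee z')\leq\lambda(\tilde m)+2^{j-1}L-(2^j-1)L\leq\lambda(\tilde m)+L/2,$$
which contradicts (\ref{separation}).

Therefore a shadow $\tilde m$ of a point $m\in X_j$ determines $\xi$. It then determines $z$, the set $I$, and $m_i$ for $i\notin I$. For $i\in I$ we have $0\leq m_i-z_i<80\cdot2^j$. So each point of $\Lambda_N$ is a shadow of at most $(80\cdot2^j)^n$ points of $X_j$. Comparing this with (\ref{shadows}), we obtain
$$\#X_j\leq(80/1999)^nN^r\leq e^{-3n}N^r.\qedhere$$
\end{proof}

The summation in the next lemma follows \cite[Lemma 3.1]{Kad26}.

\begin{lem}\label{levels}
At most $Cn2^{-n}N^r$ close points have a level which is not exceptional.
\end{lem}

\begin{proof}
We first show that, for $B\geq2$ with $B2^h\leq N$,
\begin{equation}\label{onelevel}
\#\{m\mid m\text{ is close and of level }h\}\leq CB^{-5}M_h(B)N^r.
\end{equation}
Fix $m_6,\dots,m_r$ and put $v=\prod_{i>5}p_i^{m_i}$. For a close point $m$ of level $h$ with these last coordinates, the fraction $v\xi$ has reduced denominator $q=\prod_{i\leq5}p_i^{z_i}$, and $q|vy-v\xi|=e^{-G(m)}$. Since $a_i<2^{h+1}$ for $i\leq5$, each such fraction comes from at most $2^{5(h+1)}$ points.

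Let $C_1=\max_{i\leq5}\log_2p_i$. Cover $\{0,\dots,N-1\}^5$ by at most $C(N/(B2^h))^5$ cubes in $\Z_{\geq0}^5$, each with $\lceil B2^h/C_1\rceil$ integers on a side. Consider the fractions for which $(z_1,\dots,z_5)$ lies in the cube with lowest corner $(g_1,\dots,g_5)$, and multiply them and $vy$ by $\prod_{i\leq5}p_i^{g_i}$. This does not change the product of the denominator and the error, and the new denominators are $\prod_{i\leq5} p_i^{z_i-g_i}$ with $p_i^{z_i-g_i}\leq2^{B2^h}$. So each cube accounts for at most $M_h(B)$ fractions. Summing over the cubes and over $m_6,\dots,m_r$ gives (\ref{onelevel}).

Now let $h$ be a level which is not exceptional. Let $k$ be the least integer larger than $n$ such that $h\in E_k$ or $2^{h+k}>N$. Then $h\notin E_{k-1}$ and $2^{h+k-1}\leq N$. By (\ref{onelevel}) with $B=2^{k-1}$, at most $C2^{-4k}N^r$ points have level $h$. Each $k$ arises from at most $\#E_k+1$ levels. By (\ref{Ek}), the total is at most
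$$C\sum_{k>n}k8^k2^{-4k}N^r\leq Cn2^{-n}N^r.\qedhere$$
\end{proof}

\begin{lem}\label{compare}
After at most $3r2^{-n}N^r$ points are removed, the close points of exceptional level belong to at most $Cr^28^n$ classes.
\end{lem}

\begin{proof}
Put $\kappa=2^{-n}$. The {\it run} of a close point $m$ in direction $i$ is the set of close points $m'\in\Lambda_N$ which agree with $m$ outside the $i$-th coordinate and satisfy $\xi(m')=\xi(m)$. The $i$-th coordinates of these points are exactly the integers $l$ with
\begin{equation}\label{run}
z_i\leq l\leq N-1,\qquad S-(l-m_i)\lambda_i>L.
\end{equation}
Let $\ell_i=\ell_i(m)$ be the number of points of the run. For each $i$, the runs in direction $i$ partition the close points. We remove $m$ if, for some $i$, it is among the first $\lfloor\kappa\ell_i\rfloor$ or the last $\lfloor\kappa\ell_i\rfloor$ points of its run, or if $N-m_i<\kappa N$. At most $3r\kappa N^r$ points are removed.

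Let $m$ be a remaining close point and put $W=\min\{S,N\}$. For each $i$, exactly $a_i$ points precede $m$ in its run, so
$$\kappa\ell_i<a_i+1\leq\ell_i.$$
At least $\lfloor\kappa\ell_i\rfloor$ points follow $m$, so (\ref{run}) gives $S>L+\lambda_i\lfloor\kappa\ell_i\rfloor>\kappa\ell_i/2$. As $\ell_i\leq N$, we get $\ell_i\leq2W/\kappa$. If the run ends at $N-1$, then $\ell_i\geq N-m_i\geq\kappa N$. Otherwise (\ref{run}) gives $S\leq L+\lambda_i\ell_i\leq r^2\ell_i$. In both cases $\ell_i\geq\kappa r^{-2}W$. Therefore
\begin{equation}\label{aW}
\kappa^2r^{-2}W\leq a_i+1\leq2W/\kappa\qquad(1\leq i\leq r).
\end{equation}

In particular, $S\leq G(m)\leq CS/\kappa$. Hence the level $h$ determines $W$ up to a factor $C/\kappa$, and all the levels with $2^{h+n}>N$ give $c\kappa^2N\leq W\leq N$. By (\ref{aW}), the remaining points of any one level lie in at most $C(n+\log r)$ classes. The same is true of the remaining points of all the levels with $2^{h+n}>N$ taken together. By (\ref{Ek}), the number of classes in question is at most $C(\#E_n+1)(n+\log r)\leq Cr^28^n$.
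\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
By Lemmas \ref{packing}, \ref{levels} and \ref{compare}, the proportion of close, balanced and $\theta$-deep points is at most
$$Cn2^{-n}+3r2^{-n}+Cr^28^ne^{-3n}\leq Cr^22^{-n}\leq Cr^2e^{-c\theta r}.\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{gauss}}\label{sec:main}

We begin with the corollary, which is a special case of the theorem.

\begin{proof}[Proof of Corollary \ref{gauss}]
The $3^r$ integers $u(m)$ with $m\in\{0,1,2\}^r$ are at most $r^{2Ar}<q$. So they are distinct modulo $q$, and $|H|\geq3^r$. If $\gcd(a,q)=1$, the uniform measure on $\{ah/q\mid h\in H\}$ belongs to $M_P(\T)$, and its atoms have mass $1/|H|\leq e^{-r}$. Now apply Theorem \ref{main} (i).
\end{proof}

For the theorem we need the following multilinear estimate.

\begin{prop}[\cite{Bou08}; see also \cite{BG14}]\label{bourgain}
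For every $\gamma>0$ there are $\eta,\beta,C_\gamma>0$ and a positive integer $k$ with the following property. Let $q$ be a positive integer and let $U_1,\dots,U_k\subset\Z/q\Z$ satisfy $|U_i|>q^\gamma$. Suppose that, for every divisor $q_1>q^\eta$ of $q$, each residue class modulo $q_1$ contains fewer than $q_1^{-\gamma}|U_i|$ elements of $U_i$. Then
$$\max_{\gcd(a,q)=1}\Bigl|\sum_{u_1\in U_1,\dots,u_k\in U_k}e\Bigl(\frac{au_1\cdots u_k}q\Bigr)\Bigr|\leq C_\gamma q^{-\beta}|U_1|\cdots|U_k|.$$
\end{prop}

Let $P'$ consist of the $\lfloor r/2\rfloor$ largest primes of $P$, and put
$$P''=P\setminus P',\qquad Q=\prod_{p\in P'}p,\qquad s=\lceil r^{1-\eps}\rceil.$$
Every $p\in P'$ satisfies $\sqrt r\leq p\leq r^A$. We write $\omega(q)$ for the number of prime factors of a divisor $q$ of $Q$.

The next lemma rests on a simple observation. The difference of two short products of primes from $P''$ has few prime factors in $P'$, so it is unlikely to share many of them with a random divisor of $Q$.

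\begin{lem}\label{expsum}
Let $0<\rho<1$. There is a positive integer $k=k(A,\eps,\rho)$ such that the following holds for $r\geq r_0(A,\eps,\rho)$. There are a random divisor $q$ of $Q$ and a random product $v$ of $ks$ primes from $P''$, not necessarily distinct, such that
$$\Bigl|\E\,e\Bigl(\frac{av}q\Bigr)\Bigr|\leq4e^{-s}$$
for every integer $a$ with $\#\{p\in P'\mid p\nmid a\}\geq\rho r$.
\end{lem}

\begin{proof}
Put $K=8A/\rho$ and $\gamma=\eps/(20AK)$, and take $\eta,\beta,k$ from Proposition \ref{bourgain}. Put $\sigma=Ks/r$, so that $\sigma\leq r^{-\eps/2}$ for large $r$. Let $U$ be the set of products of $s$ distinct primes from $P''$. Then
\begin{equation}\label{U}
|U|\geq\Bigl(\frac r{2s}\Bigr)^s\geq r^{\eps s/2},\qquad\max U\leq r^{As}.
\end{equation}
In particular,
\begin{equation}\label{few}
\#\{p\in P'\mid p\text{ divides }u-u'\}\leq2As\qquad(u,u'\in U,\ u\neq u').
\end{equation}
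We form $q$ by including each prime of $P'$ independently with probability $\sigma$. We put $v=u_1\cdots u_k$, where the $u_i$ are uniform on $U$ and independent of each other and of $q$.

Fix $a$ as in the statement and write $a/q=a'/q'$ in lowest terms. Then $q'$ is the product of the primes which divide $q$ but not $a$. So $\omega(q')$ is binomial, with mean between $8As$ and $Ks$. By Chernoff's inequalities,
\begin{equation}\label{event1}
4As<\omega(q')<2Ks
\end{equation}
with probability at least $1-2e^{-s}$.

For a divisor $q_1$ of $Q$, let $\pi(q_1)$ be the proportion of pairs $(u,u')\in U^2$ with $u\neq u'$ and $u\equiv u'\pmod{q_1}$. By (\ref{few}), a given pair is counted for at most $4^{As}$ divisors of $Q$. A divisor with $j$ prime factors divides $q$ with probability $\sigma^j$. Hence
$$\E\sum_{q_1\mid q,\ \omega(q_1)=j}\pi(q_1)\leq4^{As}\sigma^j.$$
By Markov's inequality, the condition
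\begin{equation}\label{event2}
\pi(q_1)\leq\sigma^{\omega(q_1)/2}\qquad\text{for all }q_1\mid q\text{ with }\omega(q_1)\geq\eta s
\end{equation}
fails with probability at most $\sum_{j\geq\eta s}4^{As}\sigma^{j/2}$. This is at most $e^{-s}$ for large $r$, because $\sigma\to0$.

Fix $q$ satisfying (\ref{event1}) and (\ref{event2}). We check the hypotheses of Proposition \ref{bourgain} for the modulus $q'$, with every $U_i$ equal to the image of $U$. By (\ref{few}) and (\ref{event1}), the elements of $U$ are distinct modulo $q'$. We have $q'\leq r^{2AKs}$, so (\ref{U}) gives
$$|U|\geq(q')^{5\gamma}.$$
Let $q_1>(q')^\eta$ be a divisor of $q'$ and put $j=\omega(q_1)$. Then $r^{Aj}\geq q_1>r^{\eta\omega(q')/2}$, so $j\geq\eta s$ by (\ref{event1}). If a residue class modulo $q_1$ contains a proportion $f$ of $U$, then (\ref{event2}) gives
$$f^2\leq\frac1{|U|}+\pi(q_1)\leq q_1^{-5\gamma}+r^{-\eps j/4}\leq2q_1^{-5\gamma}<q_1^{-2\gamma}.$$
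The last step holds for large $r$ because $q_1\geq\sqrt r$.

Thus Proposition \ref{bourgain} applies. For this $q$, the average of $e(av/q)$ over $v$ has absolute value at most $C_\gamma(q')^{-\beta}\leq C_\gamma r^{-2A\beta s}\leq e^{-s}$. The other values of $q$ have total probability at most $3e^{-s}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Let $\nu$ be the image of $\mu\times\mu$ under $(x,x')\mapsto x-x'$. Then $\nu\in M_P(\T)$ and $\nu(\{0\})=\sum_x\mu(\{x\})^2\leq e^{-r}$. By Theorem \ref{nonconc}, there is $c_1=c_1(P_0,A)>0$ such that, for large $r$,
\begin{equation}\label{ball}
\nu\{y\mid\|y\|<r^{-r/8}\}\leq e^{-c_1r}.
\end{equation}
Fix $0<\rho\leq1/10$ so small that $(e/\rho)^\rho\leq e^{c_1/2}$. Take $k$, $q$ and $v$ from Lemma \ref{expsum} and put
$$M=\lceil r^{Aks}e^s\rceil.$$
Then $v/M\leq e^{-s}$, and $\log M=O(s\log r)=o(r)$.

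Divide $\T$ into the $M$ sets
$$F_l=T_Q^{-1}\bigl[l/M,(l+1)/M\bigr),\qquad0\leq l<M,$$
and define a probability measure on $\T^2$ by
$$\Theta=\sum_{l:\,\mu(F_l)>0}\frac{\mu|_{F_l}\times\mu|_{F_l}}{\mu(F_l)}.$$
The integer $w=vQ/q$ is a product of primes from $P$, so $\widehat\mu(1)=\widehat\mu(w)$. By the Cauchy--Schwarz inequality,
$$|\widehat\mu(1)|^2\leq\sum_{l:\,\mu(F_l)>0}\frac1{\mu(F_l)}\Bigl|\int_{F_l}e(wx)\,d\mu(x)\Bigr|^2=\int e\bigl(w(x-x')\bigr)\,d\Theta(x,x').$$
Averaging over $q$ and $v$, we get
\begin{equation}\label{CS}
|\widehat\mu(1)|^2\leq\int\bigl|\E\,e\bigl(w(x-x')\bigr)\bigr|\,d\Theta(x,x').
\end{equation}

For $\Theta$-almost every pair, $y=x-x'$ satisfies $\|Qy\|<1/M$. Any $y$ with this property lies within $1/(QM)$ of $a/Q$ for an integer $a$ which is unique modulo $Q$. Let $d(y)$ be the reduced denominator of $a/Q$. We call $y$ {\it good} if $\omega(d(y))\geq\rho r$, and {\it bad} otherwise. If $y$ is good, then Lemma \ref{expsum} applies to $a$. Moreover, $wy$ is within $v/M\leq e^{-s}$ of $av/q$. Hence
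\begin{equation}\label{good}
|\E\,e(wy)|\leq(4+2\pi)e^{-s}\qquad\text{for good }y.
\end{equation}

Let $Y$ be the set of bad points. If $y\in Y$ and $d=d(y)$, then $Q/d$ is a product of at least $r/4$ primes from $P'$. Therefore $\|dy\|<d/Q\leq r^{-r/8}$. The number of possible values of $d$ is at most
$$\sum_{j\leq\rho r}\binom rj\leq(e/\rho)^{\rho r}\leq e^{c_1r/2}.$$
Since $\nu$ is invariant under each $T_d$, the inequality (\ref{ball}) gives $\nu(Y)\leq e^{-c_1r/2}$.

The terms of $\Theta$ with $\mu(F_l)<e^{-s}/M$ have total mass at most $e^{-s}$. The sum of the other terms is at most $Me^s\,\mu\times\mu$. Since $s+\log M=o(r)$, we obtain for large $r$
\begin{equation}\label{bad}
\Theta\{(x,x')\mid x-x'\in Y\}\leq e^{-s}+Me^se^{-c_1r/2}\leq2e^{-s}.
\end{equation}
By (\ref{CS}), (\ref{good}) and (\ref{bad}), we have $|\widehat\mu(1)|^2\leq13\exp(-r^{1-\eps})$. Applying this with $\eps/2$ in place of $\eps$ proves (i).

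(ii) For an integer $j\neq0$, the image of $\mu$ under $T_j$ is a non-atomic element of $M_P(\T)$, and its first Fourier coefficient is $\widehat\mu(j)$. So (i), with $\eps/2$ in place of $\eps$, gives $\sup_{j\neq0}|\widehat\mu(j)|\leq\exp(-r^{1-\eps/2})$. The Erd\H os--Tur\'an inequality states that
$$D(\mu)\leq C\Bigl(\frac1J+\sum_{j=1}^J\frac{|\widehat\mu(j)|}j\Bigr)$$
for every positive integer $J$. Taking $J=\lceil e^r\rceil$, we get $D(\mu)\leq Cr\exp(-r^{1-\eps/2})$, which is at most $\exp(-r^{1-\eps})$ for large $r$.
\end{proof}

\section{Proof of Theorems \ref{orbits} and \ref{dimension}}\label{sec:orbits}

Both lower bounds come from long blocks of zeros in the expansion to the base $g=p_1\cdots p_r$, the device used for two multipliers in \cite{Usu22}.

\begin{lem}\label{zeros}
Let $0<\rho\leq1/2$. Suppose that, for infinitely many $N$, the point $x$ is within $2g^{-N}$ of an integer multiple of $g^{-\lceil\rho N\rceil}$. Then $\Delta_P(x)\geq e^{-2\rho r}$.
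\end{lem}

\begin{proof}
Take such an $N$. If $\lceil\rho N\rceil\leq m_i\leq N-\sqrt N$ for all $i$, then $u(m)$ is divisible by $g^{\lceil\rho N\rceil}$ and is at most $g^{N-\sqrt N}$. So $\|u(m)x\|\leq2g^{-\sqrt N}$. Thus $\delta^N_{P,x}$ gives mass at least $(1-\rho)^r-o(1)$ to an arc of length $o(1)$. Finally, $1-\rho\geq e^{-2\rho}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orbits}]
Passing to complements shows that $D(\mu)=\sup_I(\mu(I)-|I|)$. This supremum may be taken over closed arcs, which shows that $D$ is upper semicontinuous in the weak* topology. So it is enough to bound $D(\mu)$ for each accumulation point $\mu$ of $\delta^N_{P,x}$. Such a $\mu$ belongs to $M_P(\T)$.

Put $\tau=\tau(x)$. We first bound $\mu(\Q/\Z)$. Let $d$ be a positive integer, and use the notation of Section \ref{sec:nonconc} for a real representative $y$ of $dx$. This number is irrational and also has irrationality exponent $\tau$. So there is $c_y>0$ such that $|y-a/q|\geq c_yq^{-2\tau}$ for all fractions $a/q$. If $m\in\Lambda_N$ is close, then
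$$c_ye^{-2\tau\lambda(z)}\leq|y-\xi|<e^{-\lambda(m)}.$$
If $m$ is also balanced, then (\ref{half}) gives $\lambda(m)\geq2LN/20=Nr\log r/80$. For large $N$, it follows that
$$A\log r\sum_{i=1}^rz_i\geq\lambda(z)\geq\frac{Nr\log r}{200\tau}.$$
So $m$ is $\theta$-deep with $\theta=1/(200A\tau)$. By (\ref{unbalanced}) and Proposition \ref{count}, the open set $\{x'\mid\|dx'\|<e^{-L}\}$ has $\delta^N_{P,x}$-measure at most $Cr^2e^{-cr/\tau}$ for all large $N$. The same bound then holds for its $\mu$-measure, and hence for $\mu(T_d^{-1}\{0\})$. It does not depend on $d$. Taking $d=l!$ and letting $l\to\infty$, we get
$$\alpha:=\mu(\Q/\Z)\leq Cr^2e^{-cr/\tau}.$$

If $\alpha=1$, there is nothing more to prove. Otherwise let $\mu'$ be the normalized restriction of $\mu$ to the irrational points. Since $T_p^{-1}(\Q/\Z)=\Q/\Z$, we have $\mu'\in M_P(\T)$. The measure $\mu'$ has no atom, because the mass of a point does not decrease under $T_p$ and an irrational point has an infinite orbit. By Theorem \ref{main} (ii),
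$$D(\mu)\leq\alpha+D(\mu')\leq Cr^2e^{-cr/\tau}+\exp(-r^{1-\eps}).$$

For the converse, let $\tau\geq3$ be an integer, $q_k=g^{\tau^k}$ and $x=\sum_{k\geq1}1/q_k$. The $k$-th partial sum $\xi_k$ has reduced denominator $q_k$, and
$$q_k^{-\tau}\leq x-\xi_k\leq2q_k^{-\tau}.$$
Hence $\tau(x)\geq\tau$, and Lemma \ref{zeros} with $N=\tau^{k+1}$ and $\rho=1/\tau$ gives $\Delta_P(x)\geq e^{-2r/\tau}$. Now let $a/q$ be a fraction with large $q$, and let $k$ be the least integer with $4q\leq q_k^{\tau-1}$. By minimality, $q_k<(4q)^{\tau/(\tau-1)}\leq(4q)^{3/2}$. If $a/q=\xi_k$, then $q\geq q_k$ and $|x-a/q|\geq q^{-\tau}$. Otherwise
$$\Bigl|x-\frac aq\Bigr|\geq\frac1{qq_k}-\frac2{q_k^\tau}\geq\frac1{2qq_k}\geq\frac{q^{-5/2}}{16}.$$
Therefore $\tau(x)=\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dimension}]
Let $x$ be irrational with $\tau(x)<\infty$ and $\Delta_P(x)\geq e^{-t}$. We apply Theorem \ref{orbits} with $\eps/2$ in place of $\eps$. For large $r$ its first term is at most $e^{-t}/2$, so
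$$Cr^2\exp\bigl(-cr/\tau(x)\bigr)\geq e^{-t}/2.$$
Since $t\geq\log r$, this gives $\tau(x)\geq cr/t$. The usual covering argument, which is the easy half of the Jarn\'ik--Besicovitch theorem, shows that $\dim_H\{x\mid\tau(x)\geq\tau_0\}\leq2/\tau_0$ for every $\tau_0>0$. The rational points are countable, so the upper bound follows.

For the lower bound, put $\rho=t/(2r)$ and $N_k=k!$. Let $E$ be the set of points whose digits to the base $g$ vanish at all positions $i$ with $\lceil\rho N_k\rceil<i\leq N_k$ for some $k$. The Hausdorff dimension of a set defined by prescribing digits is the lower density of the free positions (see \cite[Section 1.4]{BP17}). So $\dim_HE=\rho$. By Lemma \ref{zeros}, every $x\in E$ satisfies $\Delta_P(x)\geq e^{-2\rho r}=e^{-t}$.
\end{proof}

\begin{thebibliography}{BLMV09}

\bibitem[BP17]{BP17} C.J. Bishop and Y. Peres, {\it Fractals in Probability and Analysis}, Cambridge University Press, 2017.

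\bibitem[Bou08]{Bou08} J. Bourgain, {\it The sum-product theorem in $\Z_q$ with $q$ arbitrary}, J. Anal. Math. {\bf 106} (2008), 1--93.

\bibitem[BG14]{BG14} J. Bourgain and M.Z. Garaev, {\it Kloosterman sums in residue rings}, Acta Arith. {\bf 164} (2014), 43--64.

\bibitem[BGK06]{BGK06} J. Bourgain, A.A. Glibichuk and S.V. Konyagin, {\it Estimates for the number of sums and products and for exponential sums in fields of prime order}, J. London Math. Soc. (2) {\bf 73} (2006), 380--398.

\bibitem[BLMV09]{BLMV09} J. Bourgain, E. Lindenstrauss, P. Michel and A. Venkatesh, {\it Some effective results for $\times a\times b$}, Ergodic Theory Dynam. Systems {\bf 29} (2009), 1705--1722.

\bibitem[BJ26]{BJ26} P. Burton and K. Juschenko, {\it Rudolph--Johnson without dynamics: endomorphic rigidity on the circle}, arXiv:2610.07317.

\bibitem[EF10]{EF10} M. Einsiedler and A. Fish, {\it Rigidity of measures invariant under the action of a multiplicative semigroup of polynomial growth on $\T$}, Ergodic Theory Dynam. Systems {\bf 30} (2010), 151--157.

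\bibitem[Fur67]{Fur67} H. Furstenberg, {\it Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation}, Math. Systems Theory {\bf 1} (1967), 1--49.

\bibitem[Hos95]{Hos95} B. Host, {\it Nombres normaux, entropie, translations}, Israel J. Math. {\bf 91} (1995), 419--428.

\bibitem[Joh92]{Joh92} A.S.A. Johnson, {\it Measures on the circle invariant under multiplication by a nonlacunary subsemigroup of the integers}, Israel J. Math. {\bf 77} (1992), 211--240.

\bibitem[Kad26]{Kad26} S. Kadyrov, {\it Nonconcentration for circle endomorphisms and lacunary Kazhdan sets}, arXiv:2612.50253.

\bibitem[RS57]{RS57} C.A. Rogers and G.C. Shephard, {\it The difference body of a convex body}, Arch. Math. {\bf 8} (1957), 220--233.

\bibitem[Rud90]{Rud90} D.J. Rudolph, {\it $\times2$ and $\times3$ invariant measures and entropy}, Ergodic Theory Dynam. Systems {\bf 10} (1990), 395--406.

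\bibitem[Usu22]{Usu22} S. Usuki, {\it $\times a$ and $\times b$ empirical measures, the irregular set and entropy}, arXiv:2205.06605.

\end{thebibliography}

\end{document}
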